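# Binary List Decoding in Fully Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Explicit binary codes of length $O(k/\gamma^3)$ can be list decoded from a $(1-\gamma)/2$ fraction of errors when $\gamma$ is a constant. Many applications need $\gamma$ to shrink with the message length $k$, and so need construction and decoding in time polynomial in both $k$ and $1/\gamma$. In that setting the best lengths known to us are about $k/\gamma^5$ and $k^3/\gamma^3$. We obtain length $O(k/\gamma^{3+\alpha})$ for every fixed $\alpha>0$ and all $k$ and $\gamma$, with deterministic algorithms. The same construction gives $\varepsilon$-balanced codes of length $k/\varepsilon^{2+o(1)}$, close to the Gilbert–Varshamov bound, that are list decodable up to the Johnson radius in time polynomial in $k$ and $1/\varepsilon$. The codes are indexed by a tree, and each level carries its own encoding of the whole message. Our main technical result is that at each level the decoder either recovers the message or passes a much stronger signal to the level above. We also give a way to shorten the symbols of a list recoverable code at almost no cost in rate.

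## 1 Introduction

No binary code survives the corruption of half its bits. With list decoding one can come close: a random code of length $O(k/\gamma^2)$ has few codewords within relative distance $(1-\gamma)/2$ of any word. The best explicit results have the following form.

> "For each fixed $\gamma$, there is a code of length $O(k/\gamma^3)$ that can be built and list decoded in polynomial time."

The polynomial depends on $\gamma$. This matters for hardness amplification, hard-core predicates and extractors, where $\gamma$ is often an inverse polynomial in $k$. Algorithms that remain polynomial for such $\gamma$ have needed a larger power of $1/\gamma$ or a superlinear power of $k$ in the length. We remove this loss.

> "For all $k$ and $\gamma$, there is a code of length about $k/\gamma^3$ that can be built and list decoded in time polynomial in $k/\gamma$."

The difficulty comes from concatenation. An algebraic outer code needs about $k/\gamma$ positions, and its symbols are long. Shortening them with a second algebraic code costs another factor $1/\gamma$, because both codes must separately tolerate agreement $\gamma$.

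We pay this factor only once. A position is written as a sequence $(u,b_1,\dots,b_t)$. The coordinate $b_i$ selects a short piece of an outer symbol located at $(u,b_1,\dots,b_{i-1})$. It is also part of the address of the next outer symbol. So each coordinate serves both an inner code and an outer code.

The decoder works from the last coordinate to the first and keeps a table of weights at each prefix. Theorem 5.6 shows that if a level fails to reveal the message, then the average weight of the correct entry is much larger one level up, apart from a small additive error. Weights never exceed 1, so some level reveals the message.

Each level loses a factor proportional to the length of an outer symbol. In Section 7 we make this length independent of $k$, which makes the final code length linear in $k$.

## 2 Preliminaries and the Main Theorem

Logarithms are to base 2, and $\mathbb E$ denotes a uniform average. "Linear" always means $\mathbb F_2$-linear. A binary linear code is an injective linear map $C:\mathbb F_2^k\to\mathbb F_2^N$. We write a received word as $y\in\{\pm1\}^N$ and put
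$$\mathrm{cor}(y,x)=\mathbb E_{j}\; y_j(-1)^{C(x)_j}.$$
Thus $\mathrm{cor}(y,x)\ge\gamma$ exactly when $C(x)$ is within relative distance $(1-\gamma)/2$ of the received word.

**Definition 2.1.** A code is *$\varepsilon$-balanced* if $|\mathbb E_j(-1)^{C(x)_j}|\le\varepsilon$ for all $x\neq0$. To *list decode it at correlation $\gamma$* is to find, given $y$, all $x$ with $\mathrm{cor}(y,x)\ge\gamma$.

**Theorem 2.2.** *Fix an even integer $p\ge2$. Let $k\ge1$, $0<\gamma\le 1/4$ and $\Gamma=\log(1/\gamma)$. There is a binary linear code of dimension $k$ and length*
$$N\le k\cdot\gamma^{-3-\frac1{p-1}}\cdot 2^{O(\sqrt{\Gamma\log\Gamma})}$$
*with the following properties.*

1. *It can be constructed, and list decoded at correlation $\gamma$, deterministically in time $(k/\gamma)^{O(1)}$. The list has size $\gamma^{-O(1)}$.*
2. *It is $\gamma$-balanced. If $p=2$, it is $\gamma^2$-balanced.*

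*All implied constants depend only on $p$.*

## 3 Previous Work

We first describe list decoding at correlation $\gamma$. For constant $\gamma$, Guruswami and Rudra [GR08] obtained length $O(k/\gamma^3)$ by concatenating folded Reed–Solomon codes with inner codes found by search. Their running time is not polynomial in $1/\gamma$.

For time polynomial in $k/\gamma$, Guruswami and Sudan [GS00] obtained length $O(k^2/\gamma^4)$ from Reed–Solomon and Hadamard codes. Guruswami and Rudra [GR11] obtained lengths $\tilde O(k^3/\gamma^{3+\alpha})$ and $O(k/\gamma^{5+\alpha})$ for every fixed $\alpha>0$. To our knowledge these are the best previous bounds. Theirs is also the closest earlier work. We take from it the pairing of Parvaresh–Vardy codes [PV05] with dual BCH codes through a $p$-th moment bound. Our treatment of Parvaresh–Vardy codes follows Guruswami, Umans and Vadhan [GUV09], in the linear form noted by Cheraghchi [Che10].

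We turn to $\varepsilon$-balanced codes. The Gilbert–Varshamov bound gives length $O(k/\varepsilon^2)$ non-constructively. Ta-Shma [TS17] reached $k/\varepsilon^{2+o(1)}$ explicitly, using expander walks. Jeronimo, Quintana, Srivastava and Tulsiani [JQST20] gave unique decoding and list decoding at correlation $\varepsilon^{o(1)}$. Near-linear time algorithms for fixed $\varepsilon$ followed [JST21, BD22]. Richelson and Roy [RR23] reached the Johnson bound, which is correlation $\sqrt\varepsilon$. These list decoders have a superpolynomial dependence on $1/\varepsilon$.

Several outer codes also appear in multilevel concatenation [BZ74, GR09]. There the message is divided among outer codes of one length. Our outer codes have different lengths, and each encodes the entire message.

One lemma in Section 7 uses subspace designs [GX13] and the discrete Brascamp–Lieb inequality [CDKSY13]. The use of this inequality to bound list sizes is due to Brakensiek, Chen, Dhar and Zhang [BCDZ25].

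## 4 Our Contributions

Our main contribution is the tree construction and its decoder, shown in Figure 1. Section 6 draws the following consequences.

- **High-noise list decoding.** Length $O(k/\gamma^{3+\alpha})$ suffices in fully polynomial time. This improves both bounds of [GR11] and essentially matches the bound of [GR08] for constant $\gamma$.
- **Codes near the Gilbert–Varshamov bound.** There are $\varepsilon$-balanced codes of length $N=k/\varepsilon^{2+o(1)}$ that can be list decoded at correlation $\sqrt\varepsilon$ in time $N^{O(1)}$, with an absolute constant in the exponent. The construction uses no expander walks.
- **Extractors.** There is a linear one-bit strong extractor with error $\gamma$ and seed length $\log k+(3+\alpha)\log(1/\gamma)+O(1)$, for min-entropy $O(\log(1/\gamma))$.

We do not reach the non-constructive length $O(k/\gamma^2)$ for list decoding. Our decoder is for the new codes, not for Ta-Shma's. The constant exponents in the running time are large, and we have not optimized them.

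## 5 Proof of Theorem 2.2

We need outer codes of many lengths in which the same number of agreements is enough for recovery.

**Definition 5.1.** Let $M\ge4$, and let $n$ be a power of two. An *$M$-family* for $k$-bit messages, with *base* $n$, *symbol size* $s$ and *output bound* $\Lambda$, consists of a linear map
$$O_B:\mathbb F_2^k\to(\mathbb F_2^s)^{nB}$$
for each power of two $1\le B\le M$, such that:

- **(a)** if $x\ne0$, then $O_B(x)$ has fewer than $n$ zero symbols;
- **(b)** for any sets $S_j\subseteq\mathbb F_2^s$ of size at most $M$, at most $\Lambda$ messages $x$ satisfy $O_B(x)_j\in S_j$ for $n$ or more positions $j$.

*Recovery* means finding the messages in (b). A construction of such families is *efficient* if $\Lambda\le M^{O(1)}$, $ns\le 2^{O(\sqrt{\log M})}k$, and construction and recovery take deterministic time $(kM)^{O(1)}$. Here the constants are absolute.

The next proposition is proved in Section 7.

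**Proposition 5.2.** *For all $k\ge1$ and $M\ge4$ there is an efficient $M$-family with symbol size $(\log M)^{O(1)}$.*

We also use Parvaresh–Vardy codes. Let $Q,H\ge2$ be powers of two, let $d,m\ge1$, and fix an irreducible $P\in\mathbb F_Q[X]$ of degree $d$. For $f$ of degree less than $d$, put $f_i=f^{H^i}\bmod P$ and
$$\mathrm{PV}_f(b)=(f_0(b),\dots,f_{m-1}(b)),\qquad b\in\mathbb F_Q .$$
This is linear in $f$. If $f\ne0$, it vanishes for fewer than $d$ values of $b$. We include the short proof of the following known fact.

**Fact 5.3** ([PV05, GUV09]). *Let $T\subseteq\mathbb F_Q\times\mathbb F_Q^m$. Let $a\ge1$ and $1\le h\le H$ be integers with $ah^m>|T|$. Then fewer than $H^m$ polynomials $f$ satisfy $(b,\mathrm{PV}_f(b))\in T$ for at least $a+m(h-1)(d-1)$ values of $b$. They can be found deterministically in time polynomial in $Q,d,a,H^m$.*

*Proof.* By linear algebra, find a nonzero $R(X,Y_0,\dots,Y_{m-1})$ vanishing on $T$, with degree less than $a$ in $X$ and less than $h$ in each $Y_i$. For $f$ as in the statement, $R(X,f_0,\dots,f_{m-1})$ has more roots than its degree allows, so it is zero. This remains true after dividing $R$ by the largest power of $P$ that divides it.

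Now reduce modulo $P$ and substitute $Y_i=Z^{H^i}$. Distinct monomials in the $Y_i$ become distinct powers of $Z$. We obtain a nonzero polynomial of degree less than $H^m$ over the field $\mathbb F_Q[X]/(P)$, and $f$ is one of its roots. In characteristic two, irreducible polynomials and roots can be found in deterministic polynomial time [Sho90, Ber70]. ∎

**The code.** The parameters $q=2^\kappa$ and $t$ will be chosen at the end. Put $\Sigma=\mathbb F_q^{p-1}$ and $M=q^{4pt}$. There are three components.

- The *outer codes* $O_B$ form the $M$-family of Proposition 5.2, with base $n$ and symbol size $s$.
- The *middle code* is $I:\mathbb F_2^s\to\Sigma^{\mathbb F_q}$. It reads $c$ as the coefficients of a polynomial $f$ and sets $I(c)_b=\mathrm{PV}_f(b)$, with $Q=q$, $d=s$, $m=p-1$ and $H=2q$.
- The *inner code* is a dual BCH code. Let $L=2^{\lceil 2(p-1)t\kappa/p\rceil}$, and embed $\Sigma^t$ linearly in $\mathbb F_L^{p/2}$. For $z\in\mathbb F_L^{p/2}$ and $\xi\in\mathbb F_L$, put
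$$D(z)_\xi=\mathrm{Tr}\,(z_1\xi+z_2\xi^3+\dots+z_{p/2}\xi^{p-1}).$$

The nodes at depth $i$ are $U_i=[n]\times\mathbb F_q^i$, for $0\le i\le t$. The children of $u$ are $(u,b)$ for $b\in\mathbb F_q$. Identify $U_i$ with the positions of $O_{q^i}$.

Given a message $x$, each node $u\in U_i$ with $i<t$ receives the *symbol* $c(u)=O_{q^i}(x)_u$. Each node at depth $i$ also receives a *label* $\ell(u)\in\Sigma^i$. Labels at depth 0 are empty, and
$$\ell(u,b)=\big(\ell(u),\,I(c(u))_b\big).$$
The codeword is
$$C(x)=\big(D(\ell(u))\big)_{u\in U_t}.$$
This map is linear and has length $N=nq^tL$. Injectivity will follow from the bound on its bias.

For $w:\mathbb F_q\times\Sigma\to\mathbb R_{\ge0}$, define
$$\|w\|=\Big(\mathbb E_b\sum_{\sigma\in\Sigma}w(b,\sigma)^p\Big)^{1/p}.$$
The decoder is given in Figure 1. Its subroutine $\mathrm{List}$ comes from Lemma 5.5.

---

1. **(Base case)** For each $u\in U_t$ and $z\in\Sigma^t$, set
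$$W(u,z)=p^{-1/2}\,\big|\mathbb E_\xi\, y_{u,\xi}(-1)^{D(z)_\xi}\big|.$$
2. For $i=t-1,\dots,0$:
   - (i) For each $u\in U_i$ and $z\in\Sigma^i$, let $w_{u,z}(b,\sigma)=W\big((u,b),(z,\sigma)\big)$, and set $W(u,z)=\|w_{u,z}\|$.
   - (ii) Let $S(u)=\bigcup_{z\in\Sigma^i}\mathrm{List}(w_{u,z})$. Run recovery for $O_{q^i}$ on the sets $S(u)$. Keep the messages found as candidates.
3. Output the candidates $x$ with $\mathrm{cor}(y,x)\ge\gamma$.

**Figure 1:** Algorithm `Decode`.

---

We first show that the weights are bounded. The calculation at the leaves is the moment bound of [GR11].

**Lemma 5.4 (Base Case).** *Every node $u$ satisfies $\sum_zW(u,z)^p\le1$.*

*Proof.* Let $u$ be a leaf. Since $p$ is even, orthogonality of characters gives
$$\sum_{z\in\mathbb F_L^{p/2}}\big|\mathbb E_\xi\, y_{u,\xi}(-1)^{D(z)_\xi}\big|^p\le L^{-p/2}J,$$
where $J$ counts the tuples $(\xi_1,\dots,\xi_p)$ with $\sum_j\xi_j^e=0$ for all odd $e<p$.

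By squaring, these sums vanish for all $1\le e\le p$. By the Vandermonde determinant, no nonzero element occurs an odd number of times in the tuple. As $p$ is even, neither does zero. So the entries can be split into equal pairs, and $J\le p^{p/2}L^{p/2}$. This proves the claim for leaves.

For an internal node, $\sum_zW(u,z)^p$ is the average of the same quantity over its children. ∎

The next lemma shows that all but a few middle codewords collect little weight.

**Lemma 5.5.** *Let $\theta=2ps\kappa\,q^{-(1-1/p)}$. Given $w:\mathbb F_q\times\Sigma\to\mathbb R_{\ge0}$, one can find, in time polynomial in $q^p$ and $s$, a set $\mathrm{List}(w)\subseteq\mathbb F_2^s$ of size at most $q^{3p}$ such that*
$$\mathbb E_b\,w(b,I(c)_b)\le\theta\|w\|\qquad\text{for all }c\notin\mathrm{List}(w).$$
*The algorithm uses only comparisons between values of $w$, and with zero.*

*Proof.* The case $w=0$ is trivial, so scale to $\|w\|=1$. For $\lambda>0$ let
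$$T_\lambda=\{(b,\sigma):w(b,\sigma)>\lambda\}.$$
Then $|T_\lambda|\le q\lambda^{-p}$, and $T_\lambda$ is empty for $\lambda\ge q^{1/p}$.

There are at most $q^p$ distinct nonempty sets $T_\lambda$. Apply Fact 5.3 to each, with
$$a=h=\lfloor|T_\lambda|^{1/p}\rfloor+1\le 2q.$$
This is allowed because $ah^{p-1}=h^p>|T_\lambda|$. Let $\mathrm{List}(w)$ consist of all $c$ whose polynomial is found. Its size is at most $q^p(2q)^{p-1}\le q^{3p}$.

If $c\notin\mathrm{List}(w)$, then for every $\lambda>0$,
$$\#\{b:w(b,I(c)_b)>\lambda\}\le(h-1)\big(1+(p-1)(s-1)\big)\le \frac{ps\,q^{1/p}}{\lambda}.$$
Put $\lambda_0=q^{1/p-1}$. Integrating over $\lambda$,
$$\mathbb E_b\,w(b,I(c)_b)\le\lambda_0+\int_{\lambda_0}^{q\lambda_0}\frac{ps\lambda_0}{\lambda}\,d\lambda=\lambda_0(1+ps\ln q)\le\theta. \qquad ∎$$

In particular, $|S(u)|\le q^{(p-1)(t-1)+3p}\le M$, as Step 2(ii) requires.

**Notation.** Fix a message $x$, with its symbols $c(u)$ and labels $\ell(u)$.

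- $\Phi_i=\sum_{u\in U_i}W(u,\ell(u))$ is the total weight of its labels at depth $i$.
- $Z_i$ is the number of nodes at depth $i$ whose label is zero. Empty labels count as zero, so $Z_0=n$.

**Theorem 5.6.** *If $x$ is not found at depth $i$ in Step 2, then*
$$\Phi_{i+1}\le q\theta\,\Phi_i+qn .$$
*Consequently, every $x$ with $\mathrm{cor}(y,x)>\sqrt p\;q\,(2\theta)^t$ is a candidate.*

*Proof.* The children of $u\in U_i$ contribute
$$\sum_b w_{u,\ell(u)}\big(b,I(c(u))_b\big)$$
to $\Phi_{i+1}$. If $c(u)\notin S(u)$, then $c(u)\notin\mathrm{List}(w_{u,\ell(u)})$, and Lemma 5.5 bounds this contribution by $q\theta\,W(u,\ell(u))$. If $c(u)\in S(u)$, Lemma 5.4 bounds it by $q$. The second case occurs at fewer than $n$ nodes, since otherwise recovery would find $x$. This proves the first statement.

Suppose $x$ is not found at any depth. We have $\Phi_0\le n$ and $q\theta\ge1$, so induction gives $\Phi_i\le qn(2q\theta)^i$. By Step 1,
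$$\mathrm{cor}(y,x)\le\frac{\sqrt p\;\Phi_t}{nq^t}\le\sqrt p\;q\,(2\theta)^t. \qquad ∎$$

A similar recurrence controls the bias.

**Theorem 5.7.** *For $x\ne0$,*
$$\big|\mathbb E_j(-1)^{C(x)_j}\big|\le q\Big(\frac{s+1}{q}\Big)^t+\frac{p-2}{\sqrt L}.$$

*Proof.* A node with zero label has a parent with zero label. If $c(u)\ne0$, then $I(c(u))_b=0$ for fewer than $s$ values of $b$. By property (a), fewer than $n$ nodes at each depth have $c(u)=0$. Hence
$$Z_{i+1}\le sZ_i+qn,\qquad\text{and so}\qquad Z_t\le qn(s+1)^t .$$
The leaves with zero label therefore contribute at most the first term.

At any other leaf, the block is the trace of a polynomial of odd degree $e\le p-1$. The Weil–Carlitz–Uchiyama bound [CU57] states that $|\sum_{\xi\in\mathbb F_L}(-1)^{\mathrm{Tr}\,g(\xi)}|\le(e-1)\sqrt L$ for every $g$ of odd degree $e$. This gives the second term. ∎

We now choose the parameters and finish the proof of Theorem 2.2. We may assume that $\Gamma$ exceeds a sufficiently large constant depending on $p$, since decreasing $\gamma$ to a constant changes only the implied constants. For a constant $\beta$ to be fixed, take
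$$t=\Big\lceil\sqrt{\Gamma/\log\Gamma}\,\Big\rceil,\qquad \kappa=\Big\lceil\frac{p}{p-1}\cdot\frac{\Gamma}{t}+\beta\log\Gamma\Big\rceil .$$
Then $t\kappa=\frac p{p-1}\Gamma+O(\sqrt{\Gamma\log\Gamma})$, which is at most $3\Gamma$ for large $\Gamma$. It follows that $\kappa\le3t\log\Gamma$ and $\log M\le12p\Gamma$. Thus $s\le\Gamma^{O(1)}$, with an exponent independent of $\beta$. So
$$\log\big(\sqrt p\,q(2\theta)^t\big)=\tfrac12\log p+\kappa+t\log(4ps\kappa)-\Big(1-\frac1p\Big)t\kappa\le-\Gamma+\Big(\beta_0-\frac\beta2\Big)t\log\Gamma,$$
where $\beta_0$ does not depend on $\beta$. Choosing $\beta>2\beta_0$ gives
$$\sqrt p\;q\,(2\theta)^t<\gamma. \tag{1}$$
By Theorem 5.6, the decoder is correct.

*Length.* We have $n\le2^{O(\sqrt\Gamma)}k$, and
$$\log(q^tL)\le\Big(1+\frac{2(p-1)}p\Big)t\kappa+1=\Big(3+\frac1{p-1}\Big)\Gamma+O(\sqrt{\Gamma\log\Gamma}).$$

*Bias.* Since $(s+1)/q\le\theta$ and $(p-2)/\sqrt L\le p\,q^{-(1-1/p)t}\le\theta^t$, Theorem 5.7 bounds the bias by $(q+1)\theta^t$. This is less than $\gamma$ by (1). In particular, $C$ is injective. If $p=2$, the second term in Theorem 5.7 vanishes and $(s+1)/q\le(2\theta)^2$. The bias is then at most $q(2\theta)^{2t}<\gamma^2$.

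*Time and list size.* We have $M=\gamma^{-O(1)}$. Each node has at most $M$ weights. The algorithm stores their $p$-th powers, which are rationals with $O(\Gamma)$ bits. There are at most $tM^{O(1)}$ candidates, and all steps take time $(kM)^{O(1)}$. This proves Theorem 2.2. ∎

## 6 Applications

### 6.1 High-Noise List Decoding

Take an even $p$ with $1/(p-1)\le\alpha/2$. The factor $2^{O(\sqrt{\Gamma\log\Gamma})}$ is $O(\gamma^{-\alpha/2})$, so we get the following.

**Corollary 6.1.** *Fix $\alpha>0$. For all $k\ge1$ and $0<\gamma\le1/4$, there is a binary linear code of dimension $k$ and length $O(k/\gamma^{3+\alpha})$. It can be constructed, and list decoded from a $(1-\gamma)/2$ fraction of errors, in deterministic time $(k/\gamma)^{O(1)}$.*

### 6.2 Codes Near the Gilbert–Varshamov Bound

The Johnson radius for relative distance $(1-\varepsilon)/2$ is $(1-\sqrt\varepsilon)/2$. Take $p=2$ and $\gamma=\sqrt\varepsilon$. All constants are then absolute. Also $N\ge k$ and $N\ge L\ge1/\varepsilon$, so the running time is polynomial in $N$.

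**Corollary 6.2.** *For all $k\ge1$ and $0<\varepsilon\le1/16$, there is an $\varepsilon$-balanced binary linear code of dimension $k$ and length*
$$N\le\frac{k}{\varepsilon^2}\cdot2^{O\left(\sqrt{\log(1/\varepsilon)\log\log(1/\varepsilon)}\right)}.$$
*It can be constructed, and list decoded from a $(1-\sqrt\varepsilon)/2$ fraction of errors, in deterministic time $N^{O(1)}$.*

### 6.3 Extractors

We use the standard passage from codes to extractors [TZ04].

**Corollary 6.3.** *Let $C$ be the code of Corollary 6.1, and let $\Lambda=\gamma^{-O(1)}$ bound its list size. Let $X$ have min-entropy at least $\log(\Lambda/\gamma)$, and let $j$ be an independent uniform position. Then $(j,C(X)_j)$ is within statistical distance $\gamma$ of uniform. The seed $j$ has at most $\log k+(3+\alpha)\log(1/\gamma)+O(1)$ bits.*

*Proof.* Let $y_j$ be the sign of the mean of $(-1)^{C(X)_j}$. The statistical distance is half the mean of $\mathrm{cor}(y,X)$. The event $\mathrm{cor}(y,X)\ge\gamma$ has probability at most $\gamma$, so this mean is at most $2\gamma$. ∎

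## 7 Shortening the Symbols

We now prove Proposition 5.2. We begin with a family whose symbols grow logarithmically with $k$.

**Lemma 7.1.** *There is an efficient $M$-family with output bound $M^{12}$ and symbol size $O(\log^2M\cdot\log 2k)$.*

*Proof.* Put $m=\lceil\sqrt{\log M}\rceil$, $H=2^{3m}$ and $d=\lceil k/\log 2k\rceil$. Then $M^3\le H^m\le M^{12}$. Let $n$ be the least power of two that is at least $2mHd$. Let $Q$ be the least power of two that is at least $\max(2k,nM)$.

Since $d\log Q\ge k$, messages embed linearly in the polynomials of degree less than $d$. Let $O_B$ evaluate $\mathrm{PV}_f$ at $nB$ distinct points. Property (a) holds because $d\le n$.

For (b), the given sets define $T$ with $|T|\le nM^2$. Apply Fact 5.3 with $a=n/2$ and $h=H$. We have $ah^m>nM^2$ and $a+m(h-1)(d-1)\le n$.

Finally, $s=m\log Q=O(m\log(kM))$. Together with $n\le4mHd$ and $d\le2k/\log2k$, this gives $ns\le2^{O(\sqrt{\log M})}k$. ∎

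Ordinary concatenation would shorten the symbols, but it would pay the factor $B$ in both codes. The next lemma uses all ways of dividing this factor between the two codes at once.

**Lemma 7.2.** *Let $r$ be the least power of two that is at least $8\log M$. Suppose that:*

- *$O$ is an $M^{48}$-family for $k$-bit messages, with base $n$, symbol size $s$ and output bound $\Lambda$;*
- *$O'$ is an $M^4$-family for $s$-bit messages, with base $n'$, symbol size $s'$ and output bound at most $M^{48}$.*

*Then there is an $M$-family for $k$-bit messages with base $rnn'$, symbol size $rs'$ and output bound $r\Lambda$. If $O$ and $O'$ are efficient, so is the new family.*

*Proof.* Given $B\le M$, write $rB=2^\tau$. The choice of $r$ ensures that $2^\tau\le M^4$ and $2\tau+2\le r$.

The positions are the triples $(u,v,b)\in[n]\times[n']\times\{0,1\}^\tau$. For $0\le i\le\tau$, an *$i$-block* is the set of positions with a given value of $(u,b_1,\dots,b_i)$. There are $n2^i$ such blocks, each of size $n'2^{\tau-i}$.

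For each $i$, encode $x$ with $O_{2^i}$ and assign one symbol to each $i$-block. Encode that symbol across its block with $O'_{2^{\tau-i}}$. The new symbol at a position is the tuple of these $\tau+1$ values, padded with zeros to $rs'$ bits.

Let $G$ be a set of positions. Call a block *heavy* if it contains at least $n'$ positions of $G$.

**Claim.** If $|G|\ge rnn'$, then for some $i$ at least $n$ of the $i$-blocks are heavy.

Suppose not. Classify the positions of $G$ by the first $i$ for which their $i$-block is not heavy.

- For $i=0$ there are at most $n$ such blocks, so this class has fewer than $nn'$ positions.
- For $i\ge1$, the block is one of the two halves of a heavy $(i-1)$-block. So this class has fewer than $2nn'$ positions.
- The remaining positions lie in heavy $\tau$-blocks, which have size $n'$. There are fewer than $nn'$ of them.

In total $|G|<(2\tau+2)nn'\le rnn'$, which proves the claim.

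For (a), let $G$ be the set of zero positions of a nonzero message. By (a) for $O'$, the symbol assigned to a heavy block is zero. By (a) for $O$, fewer than $n$ of the $i$-blocks are heavy, for every $i$. Hence $|G|<rnn'$.

For (b), do the following for each $i$. Project the given sets onto component $i$, and run recovery for $O'_{2^{\tau-i}}$ in every $i$-block. This gives a set of at most $M^{48}$ symbols for each block. Run recovery for $O_{2^i}$ on these sets.

To see that this works, let $G$ be the set of positions where a message agrees with the given sets. Each heavy block recovers the symbol that this message assigns to it. By the claim, the message is found if $|G|\ge rnn'$. At most $(\tau+1)\Lambda$ messages are found in all, and we discard those with too few agreements.

If both families are efficient, then base times symbol size is
$$r^2n\,n's'\le2^{O(\sqrt{\log M})}ns\le2^{O(\sqrt{\log M})}k.$$
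The algorithm makes $(kM)^{O(1)}$ calls to those for $O$ and $O'$. ∎

A bounded number of these compositions leaves an iterated logarithm of $k$ in the symbol size. To remove it, we use a family found by search. The list-size argument follows [BCDZ25], and we prove the entropy inequality by the doubling method of Geng and Nair [GN14].

**Lemma 7.3.** *Let $K=2M^2$ and $k\ge K$. There is an $M$-family with symbol size $s=4K$, output bound $K$, and $ns\le32k\log K$. Construction and recovery take time $2^{k^{O(1)}}$.*

*Proof.* Put $g=\lceil k/K\rceil$, and let $n$ be the least power of two greater than $2g\log K$. Then $n\le4g\log K$, which gives the bound on $ns$.

Fix $B\le M$. We seek linear maps $\pi_1,\dots,\pi_{nB}:\mathbb F_2^k\to\mathbb F_2^{4K}$ such that
$$\sum_j\dim(V\cap\ker\pi_j)\le g\dim V\qquad\text{for every subspace $V$ with }\dim V\le K. \tag{2}$$
Choose the maps independently at random. If (2) fails for $V$ of dimension $e$, there is a set of $ge$ pairs $(j,v)$ with $v\in V$ and $\pi_jv=0$, in which the vectors paired with any one $j$ are linearly independent. For a given $e$, this has probability at most
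$$2^{ke}\binom{nB2^e}{ge}2^{-4Kge}\le\Big(\frac{3nB}{g}\,2^{-2K}\Big)^{ge}\le4^{-e}.$$
These probabilities sum to less than 1. So the maps exist, and exhaustive search finds them. Put $O_B(x)_j=\pi_jx$. Property (a) follows from (2) with $\dim V=1$.

Write $\mathrm H$ for Shannon entropy. Fix a subspace $V_0$ of dimension at most $K$. We claim that every random variable $Y$ in $V_0$ satisfies
$$F(Y):=\sum_j\mathrm H(Y\mid\pi_jY)-g\,\mathrm H(Y)\le0. \tag{3}$$
By compactness, choose a maximizer $Y$ of $F$ with the largest entropy. Let $Y'$ be an independent copy, and put $S=Y+Y'$. The chain rule gives
$$2\mathrm H(Y)=\mathrm H(S)+\mathrm H(Y\mid S),\qquad 2\mathrm H(\pi_jY)\ge\mathrm H(\pi_jS)+\mathrm H(\pi_jY\mid S).$$
Since $F(Y)=(nB-g)\mathrm H(Y)-\sum_j\mathrm H(\pi_jY)$, we get
$$2F(Y)\le F(S)+\sum_v\Pr[S=v]\,F(Y\mid S=v).$$
So $S$ is also a maximizer, and $\mathrm H(S)\le\mathrm H(Y)=\mathrm H(S\mid Y')$. Thus $S$ is independent of $Y'$. The law of $Y$ is therefore invariant under translation by differences of points in its support, so $Y$ is uniform on a coset of a subspace. For such $Y$, inequality (3) is (2). This proves the claim.

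Now suppose that $K$ distinct messages each agree with the sets $S_j$ in at least $n$ positions. Let $Y$ be uniform on these messages, and let $a_j$ of them agree at position $j$. At most $M$ of these $a_j$ messages are determined by their image under $\pi_j$, so $\mathrm H(Y\mid\pi_jY)\ge(a_j-M)/K$. Summing over $j$ and using (3),
$$g\log K\ge n-\frac{nBM}{K}\ge\frac n2 .$$
This contradicts the choice of $n$, and (b) follows. Recovery tries all messages. ∎

*Proof of Proposition 5.2.* We apply Lemma 7.2 three times. Each application replaces $M$ by a fixed power of $M$ in the earlier families, so all constants remain absolute.

First take both $O$ and $O'$ from Lemma 7.1. This gives an efficient family with symbol size
$$s\le(\log M)^{O(1)}\log\log 4k .$$

Next use this family as $O$. If $s<2M^8$, take $O'$ from Lemma 7.1. Otherwise take it from Lemma 7.3, with $M^4$ in place of $M$. In that case $s\le(\log s)^{O(1)}\log\log4k$, so $s=O((\log\log4k)^2)$. Each call to $O'$ then takes time $2^{s^{O(1)}}=O(k)$, and $O'$ meets the size and output requirements for efficiency. In either case we obtain an efficient family with symbol size $M^{O(1)}$.

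Finally, use that family as $O$ and take $O'$ from Lemma 7.1. The symbol size becomes $(\log M)^{O(1)}$. ∎
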